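\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Div}{div}

\title[The cohomological equation along stable foliations]{The cohomological equation along stable foliations of Anosov systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

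\begin{document}

\begin{abstract}
We solve the cohomological equation along the stable foliation of an arbitrary smooth Anosov diffeomorphism, in every dimension and every degree. A smooth form which is closed along the leaves has a H\"older, leafwise smooth primitive if and only if it is annihilated by finitely many distributions, and these come from Ruelle resonances. No bunching and no smoothness of the foliation is assumed. This extends to all Anosov diffeomorphisms the picture found by Giulietti and Liverani on the two-torus. We prove the same result for the horospherical foliation of closed manifolds of dimension $n\geq 4$ with curvature in $[-a^2,-1]$, where $a<2-\frac{2}{n-1}$. For $n\leq 3$ finiteness already fails in constant curvature.
\end{abstract}

\maketitle

\section{Introduction}

If $\F$ is a foliation of a closed Riemannian manifold $M$ and $\phi$ is a function on $M$, then a bounded vector field $Y$ which is tangent to the leaves and solves the \emph{cohomological equation}
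\begin{equation}\label{eq:div}
\Div_\F Y=\phi
\end{equation}
controls the integral of $\phi$ over any domain in a leaf by the size of the boundary of that domain. The same equation appears when one tries to identify two volume forms along the leaves. For leaves of dimension one these are the classical problems of ergodic integrals and time changes of a flow.

In general the functions for which \eqref{eq:div} can be solved do not even form a closed subspace of $C^\infty(M)$, as linear foliations with Liouville slope show. There are however foliations for which solvability is decided by a discrete list of distributions, and for which these distributions are eigenvectors of a hyperbolic system contracting the leaves:
\begin{itemize}
\item horocycle flows in constant negative curvature \cite{FF03};
\item stable flows of linear pseudo-Anosov maps \cite{FGL19}, and Heisenberg nilflows renormalized by an automorphism \cite{BS20};
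\item stable flows of nonlinear Anosov diffeomorphisms of the two-torus \cite{GL19}.
\end{itemize}
Giulietti and Liverani introduced the last example as a model for a principle that they expected to hold much more generally: the obstructions to the cohomological equation should be the Ruelle resonant distributions of the contracting system, with no need for an algebraic structure.

In all three examples the foliation is differentiable away from its singularities, and a solution is found by integrating along an orbit. Both features are lost in higher dimension. The stable foliation is then typically only H\"older continuous. Its leaves are contracted at different rates in different directions, they come with no group action, and \eqref{eq:div} is an underdetermined partial differential equation on each of them.

The purpose of this article is to establish the principle in arbitrary dimension. We do this in full for diffeomorphisms, and under a pinching condition for flows. The main points are the following.
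\begin{enumerate}
\item For every smooth Anosov diffeomorphism, \eqref{eq:div} has only finitely many obstructions. The same is true of the equation $d_\F\eta=\omega$ for closed forms of any degree.
\item The same holds for horospheres in pinched variable negative curvature from dimension $4$ on. In dimensions $2$ and $3$ there are infinitely many obstructions in constant curvature.
\item Integrals over arbitrary chains in the leaves are described by finitely many terms, up to an error bounded by the volume of the boundary.
\end{enumerate}

\subsection{Statement of the main results}
Let $M$ be a closed connected manifold. Let $f$ be either a $C^\infty$ Anosov diffeomorphism of $M$, or the time-one map of a $C^\infty$ Anosov flow $\varphi_t$ with generator $X$. We write
\[
TM=E_0\oplus E_s\oplus E_u,\qquad r:=\dim E_s,
\]
where $E_0=0$ in the first case and $E_0=\R X$ in the second. Let $\F$ be the strong stable foliation and $d_\F$ the exterior derivative along its leaves. A \emph{leafwise $p$-form} is a section of $\Lambda^pE_s^*$, with complex coefficients. We call a leafwise form or vector field \emph{regular} if it is H\"older continuous on $M$, for some positive exponent, and all its derivatives along the leaves exist and are continuous on $M$.

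Natural leafwise forms, such as the Riemannian volume of the leaves, depend on the tangent space of the leaf and need not be restrictions of smooth forms on $M$. To include them, let $\G\to M$ be the Grassmann bundle of $r$-planes in $TM$, let $\mc T\to\G$ be the tautological bundle, and let $\sigma:M\to\G$ be the section $\sigma(x)=E_s(x)$. Every $u\in C^\infty(\G;\Lambda^p\mc T^*)$ defines a regular leafwise form $u_\F:=u\circ\sigma$. The restrictions to $\F$ of smooth $p$-forms on $M$ are all of this type. For $1\leq p\leq r$ set
\begin{equation}\label{eq:ZB}
Z^p:=\{u\,|\,d_\F u_\F=0\},\qquad B^p:=\{u\,|\,u_\F=d_\F\eta \text{ for some regular }\eta\}\subset Z^p.
\end{equation}
These spaces are invariant under the push-forward $f_*$, and $Z^p$ is closed in the $C^\infty$ topology. The slowest rate at which $(p-1)$-dimensional volumes in the leaves are contracted is
\begin{equation}\label{eq:beta}
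\beta_p:=-\lim_{n\to\infty}\frac1n\log\sup_{x\in M}\big\|\Lambda^{p-1}df^n|_{E_s(x)}\big\|.
\end{equation}
Thus $\beta_1=0$, and $\beta_p>0$ for $p\geq2$.

\begin{theorem}\label{thm:diffeo}
Let $f$ be a smooth Anosov diffeomorphism and let $1\leq p\leq r$.
\begin{enumerate}[(i)]
\item The space $B^p$ is closed and has finite codimension in $Z^p$. In other words, there are distributions $D_1,\dots,D_m$ such that, for $u\in Z^p$, the equation $d_\F\eta=u_\F$ has a regular solution if and only if $D_1(u)=\dots=D_m(u)=0$.
\item A solution can be chosen to depend linearly and continuously on $u\in B^p$, with respect to a H\"older norm $C^\alpha$ with a fixed $\alpha>0$ and to every leafwise $C^k$ norm.
\item The eigenvalues of $f_*$ on $Z^p/B^p$ have modulus at least $e^{\beta_p}$. The $D_j$ can be taken to be finite sums of generalized Ruelle eigendistributions of the transfer operator \eqref{eq:L}.
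\item If $f$ is transitive, every $u\in Z^1$ such that $u_\F$ has a continuous primitive belongs to $B^1$.
\end{enumerate}
\end{theorem}

Only the last part uses transitivity. For $p=r$ every form is closed and the equation is \eqref{eq:div}.

For flows we take smooth $p$-forms $u$ on $M$ as data. We write $u_\F$ for the restriction of $u$ to the leaves, and define $Z^p$ and $B^p$ by \eqref{eq:ZB}. A flow may have infinitely many resonances in a vertical strip, so one needs a condition which keeps them to the left of $\beta_p$. Set
\begin{equation}\label{eq:gamma}
\gamma_p:=\lim_{t\to\infty}\frac1t\log\sup_{x\in M}\frac{\|\Lambda^pd\varphi_{-t}|_{E_s(x)}\|}{|\det d\varphi_{-t}|_{E_s(x)}|^{1/2}}.
\end{equation}

\begin{theorem}\label{thm:flow}
Let $\varphi_t$ be a smooth contact Anosov flow, let $1\leq p\leq r$, and assume that $\gamma_p<\beta_p$. Then parts (i) and (ii) of Theorem~\ref{thm:diffeo} hold. The $D_j$ can be taken to be finite sums of generalized eigendistributions associated with Pollicott--Ruelle resonances on $p$-forms of real part at least $\beta_p$.
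\end{theorem}

The main example is the geodesic flow on the unit tangent bundle $M=SV$ of a closed negatively curved manifold $V$. The leaves are then the horospheres, which we equip with the metric induced by $V$. For a diffeomorphism we equip the leaves with the metric induced by any smooth metric on $M$. In both cases let
\[
\mc B:=\{\phi\in C^\infty(M)\,|\,\text{\eqref{eq:div} has a regular solution }Y\}.
\]

\begin{theorem}\label{thm:geodesic}
Let $V$ be a closed connected Riemannian manifold of dimension $n$ with sectional curvatures in $[-a^2,-1]$.
\begin{enumerate}[(i)]
\item If $a<1+(n-3)/p$, then $\gamma_p<\beta_p$. In particular, if $n\geq4$ and $a<2-\frac2{n-1}$, then Theorem~\ref{thm:flow} applies in every degree, and $\mc B$ is closed and of finite codimension in $C^\infty(SV)$.
\item Assume that $V$ is oriented and has constant curvature $-1$. If $n\leq3$, then $\mc B$ has infinite codimension. If $n\geq4$, its codimension is at least the number of eigenvalues of the Laplacian of $V$ in $[0,n-2]$, counted with multiplicity.
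\end{enumerate}
\end{theorem}

Thus the restriction $n\geq 4$ is necessary. For $n\geq4$ the number of obstructions is unbounded along the cyclic covers of a hyperbolic manifold with positive first Betti number, and such manifolds exist in every dimension \cite{Mil76}. We do not know whether the pinching constant is optimal, and we prove nothing about the closedness of $B^p$ for flows with $\gamma_p\geq\beta_p$.

We finish with the consequences for integrals over leaves and for leafwise volume forms.

\begin{corollary}\label{cor:main}
\begin{enumerate}[(i)]
\item In the setting of Theorem~\ref{thm:diffeo} or Theorem~\ref{thm:flow}, let $m=\dim Z^p/B^p$ and choose $u_1,\dots,u_m\in Z^p$ with $D_i(u_j)=\delta_{ij}$. There are $C$ and $k$ such that, for all $u\in Z^p$ and every piecewise smooth $p$-chain $c$ in a leaf,
\[
\Big|\int_cu_\F-\sum_{j=1}^mD_j(u)I_j(c)\Big|\leq C\|u\|_{C^k}\vol(\partial c),\qquad I_j(c):=\int_c(u_j)_\F .
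\]
The vector $I=(I_1,\dots,I_m)$ satisfies $|I(f^{-1}c)-\Theta I(c)|\leq C\vol(\partial c)$, where $\Theta_{ji}:=D_i(f_*u_j)$.
\item For every smooth Anosov diffeomorphism, $\mc B$ is closed and of finite codimension in $C^\infty(M)$.
\item Let $\rho_0,\rho_1$ be positive smooth functions with $\rho_0-\rho_1\in\mc B$. Then a homeomorphism of $M$, which restricts to a diffeomorphism of each leaf, carries $\rho_0\vol_\F$ to $\rho_1\vol_\F$.
\end{enumerate}
\end{corollary}

When the leaves are oriented curves, (ii) and (iii) say that two smooth time changes of the stable flow of an Anosov diffeomorphism are topologically conjugate as soon as finitely many numbers agree.

\subsection{Relation to previous results}
The closest work is that of Giulietti and Liverani \cite{GL19}, who treat $M=\mathbb T^2$. They also study Lipschitz solutions and maps of finite smoothness, which we do not. Baladi \cite{Bal22} and Forni \cite{For22} showed afterwards that no power deviations of ergodic integrals occur on the two-torus. For flows with $r=1$, Adam and Baladi \cite{AB22} obtained expansions of horocycle integrals under hypotheses that hold for suitably bunched three-dimensional contact flows. Faure and Guillarmou \cite{FG18} proved the horocyclic invariance of the leading resonant states for contact flows in dimension three. Galli \cite{Gal24} relates the resonances of Anosov diffeomorphisms in any dimension to the de Rham cohomology of the ambient manifold.

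For leaves of dimension at least two, the results known to us require a homogeneous or a flat structure. They include the leafwise cohomology of algebraic Anosov diffeomorphisms \cite{DD03}, the equidistribution of horospheres in homogeneous spaces \cite{Edw17}, and the deviations and the cohomology of self-similar tilings and flat solenoids \cite{BSo13,ST18,Tre23}. The comparison of eigenvalues with the growth rate of boundaries, which is the role of $\beta_p$, is familiar from the work on tilings.

Our proofs use several known techniques. The lift to the Grassmann bundle is due to Gou\"ezel and Liverani \cite{GoL08} and is also used in \cite{GL19}. The norms of Section~\ref{sec:microlocal} are a simple version of those in \cite{BT07,FRS08}. The regularization of forms by averaging over flows goes back to de Rham \cite{dR84}. We use it in the product form which Guedes Bonthonneau, Guillarmou, Hilgert and Weich \cite{GGHW25} apply to Koszul complexes, and as in that paper we treat the directions in which the generator is elliptic separately from the hyperbolic ones. Theorem~\ref{thm:flow} relies on the high frequency bounds of Faure and Tsujii \cite{FT24}, which extend the scalar results of \cite{Tsu12} to vector bundles.

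\subsection{Outline of the article}
Section~\ref{sec:prelim} collects the properties of stable foliations that we need. In Section~\ref{sec:parametrix} we construct primitives by summing smoothing homotopies over all scales. In Section~\ref{sec:microlocal} we show that the sum converges under finitely many linear conditions, and we prove Theorems~\ref{thm:diffeo} and~\ref{thm:flow}. Section~\ref{sec:applications} contains the proofs of Corollary~\ref{cor:main} and Theorem~\ref{thm:geodesic}. The facts about pseudodifferential operators that we use are listed in Appendix~\ref{sec:appendix}.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{The stable foliation}
We use the following standard facts, see \cite{HPS77,PSW97}. The bundle $E_s$ is H\"older continuous, and we fix an exponent $\alpha_0\in(0,1)$ for it. There is a finite atlas of foliation charts
\[
\kappa:U\to(-1,1)^r\times(-1,1)^{\dim M-r},\qquad \kappa=(x,y),
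\]
each of which extends to a neighborhood of $\overline U$. The maps $\kappa$ and $\kappa^{-1}$ are H\"older continuous. The maps $\kappa^{-1}(\cdot,y)$ parametrize the plaques smoothly and depend continuously on $y$ in the $C^\infty$ topology. By interpolation, the coordinate fields $\partial_{x_i}$ are H\"older sections of $E_s$.

In a chart we write a leafwise form as $\omega=\sum_I\omega_I(x,y)dx^I$. Besides the H\"older norms $\|\cdot\|_{C^\alpha}$ on $M$, we use for integers $k,q\geq0$ the norms
\[
\|\omega\|_k:=\sup_{|\nu|\leq k}|\partial_x^\nu\omega_I(x,y)|,\qquad
|\omega|_{-q}:=\sup\Big|\int\omega_I(x,y)\psi(x)\,dx\Big|.
\]
The suprema run over all charts, all $I$ and all points or plaques. In the second one, $\psi$ runs over the functions in $C_c^\infty((-1,1)^r)$ with $\|\psi\|_{C^q}\leq1$.

The operators $f^*$ and $f_*$ are bounded on $C^\alpha$ for $\alpha\leq\alpha_0$. Since the iterates of $f$ contract the leaves exponentially, the chain rule shows that their leafwise derivatives of any fixed order are uniformly bounded. Hence
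\begin{equation}\label{eq:uniform}
\|(f^n)^*\omega\|_k\leq C_k\|\omega\|_k,\qquad n\geq0.
\end{equation}

\subsection{A common setting for maps and flows}\label{sec:common}
If $f$ is an Anosov diffeomorphism, we set
\[
\M:=\G,\qquad \E:=\Lambda^p\mc T^*,\qquad K:=\sigma(M),
\]
and we let $\hat f$ be the diffeomorphism of $\M$ induced by $df$. It preserves $K$ and lifts smoothly to $\E$. The section $\sigma$ maps the plaques of $\F$ to smooth submanifolds of $\M$, which again depend continuously on $y$ in the $C^\infty$ topology. Let $\hat E_s\to K$ be the bundle of their tangent spaces. Let $\hat E_u\to K$ be the preimage of $E_u$ under the differential of $\G\to M$, and put $\hat E_0:=0$. Then
\begin{equation}\label{eq:splitting}
T_K\M=\hat E_0\oplus\hat E_s\oplus\hat E_u
\end{equation}
is a continuous invariant splitting. The bundle $\hat E_s\cong E_s$ is exponentially contracted. The vertical subbundle of $\hat E_u$ is isomorphic to $\operatorname{Hom}(E_s,E_u)$, where $\hat f$ acts by $\ell\mapsto df\circ\ell\circ df^{-1}$, and the quotient is $E_u$. Both are exponentially expanded, and therefore so is $\hat E_u$.

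If $f=\varphi_1$, we set
\[
\M:=K:=M,\qquad \E:=\Lambda^pT^*M,\qquad \hat f:=f,\qquad \sigma:=\Id,
\]
and \eqref{eq:splitting} is the Anosov splitting. We denote by $\X$ the Lie derivative along $X$, acting on sections of $\E$. For a diffeomorphism we put $\X:=0$.

In both cases the data are the smooth sections $u$ of $\E$, and $(\hat f_*u)_\F=f_*u_\F$. The map $u\mapsto u_\F$ is continuous for $\|\cdot\|_{C^{\alpha_0}}$ and for each $\|\cdot\|_k$.

\section{A parametrix for the leafwise complex}\label{sec:parametrix}

This section applies to every Anosov diffeomorphism and every Anosov flow. We fix an integer $T\geq1$ and write $F:=f^T$. The goal is the following criterion.

\begin{prop}\label{prop:criterion}
Let $q\geq0$ and $\gamma<\beta_p$. Let $\omega$ be a regular leafwise $p$-form of class $C^{\alpha_0}$ with $d_\F\omega=0$, and assume that
\begin{equation}\label{eq:growth}
C_\omega:=\sup_{n\geq0}e^{-\gamma Tn}|F^n_*\omega|_{-q}<\infty.
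\end{equation}
Then there is a regular form $\eta$, depending linearly on $\omega$, with $d_\F\eta=\omega$ and
\[
\|\eta\|_{C^\alpha}\leq C(C_\omega+\|\omega\|_{C^{\alpha_0}}),\qquad\|\eta\|_k\leq C_k(C_\omega+\|\omega\|_k)\quad\text{for all }k.
\]
The exponent $\alpha>0$ and the constants do not depend on $\omega$.
\end{prop}

The assumption controls $F_*^n\omega$ only in a weak norm. In the supremum norm these forms typically grow faster than $e^{\beta_pTn}$. We therefore need a homotopy between two consecutive scales which is itself a smoothing operator.

\subsection{Smoothing homotopies}
In each chart choose a cutoff function $\vartheta$ which is smooth and compactly supported in the coordinates $(x,y)$, in such a way that the sets $\{\vartheta\neq0\}$ cover $M$. Let $Y_1,\dots,Y_l$ be the list of all the fields $\vartheta\partial_{x_i}$. They span $E_s$ at every point. The flow $\psi^j_s$ of $Y_j$ preserves every leaf, is smooth in the coordinates of its own chart, and is the identity outside a compact subset of that chart.

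Take $\rho\in C_c^\infty((-\eps,\eps))$ with $\int\rho=1$, and define
\[
R_j:=\int\rho(s)(\psi_s^j)^*\,ds,\qquad Q_j:=-\int\rho(s)\int_0^s(\psi^j_t)^*\iota_{Y_j}\,dt\,ds.
\]
The operator $R_j$ commutes with $d_\F$, and Cartan's formula gives $d_\F Q_j+Q_jd_\F=\Id-R_j$. Therefore
\begin{equation}\label{eq:homotopy}
d_\F Q+Qd_\F=\Id-R,\qquad\text{where }\ R:=R_1\cdots R_l,\quad Q:=\sum_{j=1}^lR_1\cdots R_{j-1}Q_j.
\end{equation}
The operators $R':=F^*RF_*$ and $Q':=F^*QF_*$ satisfy the same identity. We set
\[
S:=RQ'-QR'.
\]

\begin{lemma}\label{lem:smoothing}
If $\eps$ is small enough, the following holds.
\begin{enumerate}[(i)]
\item The operators $Q$, $R$ and $S$ preserve regular forms. They are bounded for each norm $\|\cdot\|_k$, and bounded from $C^{\alpha_0}$ to $C^{\alpha_1}$ for some $\alpha_1\in(0,\alpha_0]$.
\item For all $k$ and $q$ one has $\|R\omega\|_k+\|S\omega\|_k\leq C_{k,q}|\omega|_{-q}$.
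\item $d_\F S+Sd_\F=R-F^*RF_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the operators $(\psi_s^j)^*$ for $|s|\leq\eps$, together with $\iota_{Y_j}$, $F^*$ and $F_*$. Along the leaves they are compositions of diffeomorphisms and bundle maps whose leafwise derivatives are all continuous and uniformly bounded. So they are uniformly bounded for $\|\cdot\|_k$. Their transposes send a test function on a plaque to a bounded number of test functions with comparable $C^q$ norms, so they are also uniformly bounded for $|\cdot|_{-q}$.

In the chart of $Y_j$, the operators $(\psi_s^j)^*$ and $\iota_{Y_j}$ preserve the H\"older classes in the variables $(x,y)$. Passing to this chart and back only changes the H\"older exponent. Thus for each $\alpha>0$ all of the above operators are uniformly bounded from $C^\alpha$ to some $C^{\alpha'}$ with $\alpha'>0$. This proves (i).

For (ii), write $\Psi_s:=\psi^l_{s_l}\circ\dots\circ\psi^1_{s_1}$, so that
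\[
R\omega=\int\rho(s_1)\cdots\rho(s_l)\,\Psi_s^*\omega\,ds.
\]
Near any point of $M$ some $r$ of the fields $Y_j$ form a basis of $E_s$. We apply the inverse function theorem along the plaques, with $y$ as a continuous parameter. By compactness, for small $\eps$ the corresponding $r$ variables $s_j$ can be replaced by the plaque coordinate $x'$ of $\Psi_s(x,y)$. All derivatives of this change of variables with respect to $x$, $x'$ and the remaining $s_j$ are uniformly bounded. After integrating in the remaining variables we get, on finitely many open sets covering $M$,
\[
(R\omega)_I(x,y)=\sum_J\int k_{IJ}(x,x',y)\,\omega_J(x',y)\,dx'.
\]
Here $k_{IJ}$ is compactly supported in $x'$, and all its derivatives in $(x,x')$ are uniformly bounded. This gives the estimate for $R$, and hence for $R'$. As $Q'$ is bounded for $|\cdot|_{-q}$ and $Q$ is bounded for $\|\cdot\|_k$, the estimate for $S$ follows.

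Finally $R$ and $R'$ commute with $d_\F$, so $d_\F S+Sd_\F=R(\Id-R')-(\Id-R)R'=R-R'$.
\end{proof}

\subsection{Summation over scales}
\begin{proof}[Proof of Proposition~\ref{prop:criterion}]
We define
\begin{equation}\label{eq:series}
\eta:=Q\omega+\sum_{n\geq0}\eta_n,\qquad\eta_n:=(F^n)^*SF_*^n\omega.
\end{equation}
Choose $\beta\in(\gamma,\beta_p)$ and put $\delta:=T(\beta-\gamma)>0$. By Lemma~\ref{lem:smoothing}(ii), the $(p-1)$-form $SF_*^n\omega$ satisfies $\|SF^n_*\omega\|_k\leq C_kC_\omega e^{\gamma Tn}$. Using \eqref{eq:beta}, \eqref{eq:uniform} and Lemma~\ref{lem:smoothing}(i) in turn, we obtain
\[
\|\eta_n\|_0\leq CC_\omega e^{-\delta n},\qquad
\|\eta_n\|_k\leq C_kC_\omega e^{\gamma Tn},\qquad
\|\eta_n\|_{C^{\alpha_1}}\leq C^{n+1}\|\omega\|_{C^{\alpha_0}}.
\]
The growth rate in the second estimate does not depend on $k$. We now use the interpolation inequalities
\[
\|\eta_n\|_j\leq C_k\|\eta_n\|_0^{1-j/k}\|\eta_n\|_k^{j/k},\qquad
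\|\eta_n\|_{C^{\tau\alpha_1}}\leq C\|\eta_n\|_0^{1-\tau}\|\eta_n\|_{C^{\alpha_1}}^\tau,
\]
with $k$ large compared with $j$ and with $\tau>0$ small. They show that \eqref{eq:series} converges exponentially fast for every norm $\|\cdot\|_j$ and in $C^\alpha$, where $\alpha:=\tau\alpha_1$. So $\eta$ is regular and satisfies the stated bounds.

Put $R^{(n)}:=(F^n)^*RF_*^n$. Since $\omega$ is closed, \eqref{eq:homotopy} and Lemma~\ref{lem:smoothing}(iii) give
\[
d_\F Q\omega=\omega-R^{(0)}\omega,\qquad d_\F\eta_n=R^{(n)}\omega-R^{(n+1)}\omega.
\]
Moreover $\|\Lambda^pdF^n|_{E_s}\|\leq C\|\Lambda^{p-1}dF^n|_{E_s}\|$, so Lemma~\ref{lem:smoothing}(ii) yields $\|R^{(n)}\omega\|_0\leq CC_\omega e^{-\delta n}$. The sum telescopes, and $d_\F\eta=\omega$.
\end{proof}

\section{Finitely many obstructions via microlocal analysis}\label{sec:microlocal}

We now show that \eqref{eq:growth} holds for $\omega=u_\F$ when $u$ satisfies finitely many linear conditions. We work in the setting of Section~\ref{sec:common}. We first construct a norm on sections of $\E$ which dominates $|u_\F|_{-q}$. We then prove that the transfer operator contracts this norm as strongly as we wish, up to terms in a Sobolev space of very negative order. For diffeomorphisms these terms are compact. For flows they are controlled by \cite{FT24}.

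\subsection{The anisotropic norm}
Fix a Riemannian metric on $\M$, and a Hermitian metric and a connection on $\E$. Let $J:=(1+\nabla^*\nabla)^{1/2}$ and $\|u\|_{H^s}:=\|J^su\|_{L^2}$. For a covector $\xi$ based at a point of $K$, let $\xi_0,\xi_s,\xi_u$ be its restrictions to the three summands of \eqref{eq:splitting}. The sets
\[
\mc C_1:=\{|\xi_s|\leq|\xi_0|+|\xi_u|\},\qquad\mc C_2:=\{|\xi_s|\geq2|\xi_0|+2|\xi_u|\}
\]
of non-zero covectors over $K$ are disjoint closed cones in $T^*\M\setminus0$. Choose $A\in\Psi^0(\M;\E)$ with scalar principal symbol taking values in $[0,1]$, and such that
\begin{equation}\label{eq:A}
\WF(\Id-A)\cap\mc C_1=\emptyset,\qquad\WF(A)\cap\mc C_2=\emptyset.
\end{equation}
For an integer $N\geq1$ define
\[
\|u\|_{\mc H_N}^2:=\|Au\|_{H^N}^2+\|u\|_{H^{-N}}^2.
\]
Let $\mc H_N$ be the closure of $C^\infty(\M;\E)$ in the Hilbert space $\{u\in H^{-N}\,|\,Au\in H^N\}$. It embeds compactly in $H^{-k}$ for $k>N$.

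\begin{lemma}\label{lem:plaques}
If $N>\frac12\dim\M$ and $q>N+\frac12\dim\M$, then $|u_\F|_{-q}\leq C\|u\|_{\mc H_N}$ for all $u\in C^\infty(\M;\E)$.
\end{lemma}

\begin{proof}
The quantity $|u_\F|_{-q}$ is a supremum of expressions $|\ell(u)|$, where
\[
\ell(u)=\int\langle u(\iota(x)),e(x)\rangle\,\psi(x)\,dx,\qquad\|\psi\|_{C^q}\leq1.
\]
Here $\iota=\sigma\circ\kappa^{-1}(\cdot,y)$ is a smooth embedding with image in $K$ and tangent spaces $\hat E_s$, and $e$ is a smooth section of $\iota^*\E^*$. Both range over compact sets in the $C^\infty$ topology. By the Sobolev embedding, $|\ell(Au)|\leq C\|Au\|_{C^0}\leq C\|Au\|_{H^N}$.

It remains to see that ${}^t(\Id-A)\ell$ is bounded in $H^N$, uniformly in $\ell$. By \eqref{eq:A}, the wavefront set of ${}^t(\Id-A)$ is disjoint from the closed cone $\{\xi_s=0\}\subset T_K^*\M$, which contains the conormal bundles of all the images of the maps $\iota$. Using a fine partition of unity, we can thus assume that $\ell$ is supported in a small coordinate ball, and that over this ball the wavefront set is contained in a fixed open cone of frequencies $\zeta$ on which $|\partial_x(\zeta\cdot\iota(x))|\geq c|\zeta|$. The Fourier transform
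\[
\hat\ell(\zeta)=\int e^{-i\zeta\cdot\iota(x)}e(x)\psi(x)\,dx
\]
is uniformly bounded. Integrating by parts $q$ times shows that it is uniformly $O(|\zeta|^{-q})$ on that cone. Since $q>N+\frac12\dim\M$, this gives the uniform bound in $H^N$. Hence $|\ell((\Id-A)u)|\leq C\|u\|_{H^{-N}}$.
\end{proof}

\subsection{A Lasota--Yorke inequality}
Let $g:=\hat f^T$, and let $\Phi\xi:=\xi\circ dg^{-1}$ be its lift to $T^*\M$. Given $\mu>1$, for $T$ large we have, over $K$,
\[
|(\Phi\xi)_s|\geq\mu|\xi_s|,\qquad|(\Phi\xi)_u|\leq\mu^{-1}|\xi_u|.
\]
Consider the invariant set $\Sigma:=\{\xi\in T^*_K\M\setminus0\,|\,\xi_0=0\}$, on which $|\xi|$ is comparable to $|\xi_s|+|\xi_u|$. If $\xi\in\Sigma$ and $\Phi\xi\notin\mc C_2$, then $|\xi_s|<2\mu^{-2}|\xi_u|$ and $|\Phi\xi|\leq C\mu^{-1}|\xi|$. If $\xi\in\Sigma\setminus\mc C_1$, then $|\Phi\xi|\geq C^{-1}\mu|\xi|$. The constant $C$ does not depend on $T$. In view of \eqref{eq:A}, we can therefore fix $T$ such that every $\xi\in\Sigma$ satisfies
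\begin{align}
\Phi\xi\in\WF(A)\ &\Longrightarrow\ \xi\notin\WF(\Id-A)\text{ and }|\Phi\xi|<\tfrac12|\xi|,\label{eq:cone1}\\
\xi\in\WF(\Id-A)\ &\Longrightarrow\ |\Phi\xi|>2|\xi|.\label{eq:cone2}
\end{align}
Since wavefront sets are closed, the covectors of $T^*\M\setminus0$ which satisfy both implications form an open cone $\Gamma\supset\Sigma$.

For a diffeomorphism, $\Sigma=T^*_K\M\setminus0$. So we can choose $\chi\in C^\infty(\M;[0,1])$, equal to $1$ on $K$, such that $\Gamma$ contains all non-zero covectors over the support of $\chi$. We let $P$ be the operator of multiplication by $\chi$.

For a flow we take $\chi:=1$. We choose $P\in\Psi^0(\M;\E)$, with scalar principal symbol taking values in $[0,1]$, such that $\WF(P)\subset\Gamma$ and $\WF(\Id-P)\cap\Sigma=\emptyset$.

In both cases the \emph{transfer operator} is
\begin{equation}\label{eq:L}
\mc Lu:=g_*(\chi u).
\end{equation}
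With $F=f^T$ as before, it satisfies
\begin{equation}\label{eq:intertwine}
(\mc L^nu)_\F=F^n_*u_\F.
\end{equation}
None of these choices depends on $N$. We write $C_g$ for the norm of $g_*$ on $L^2$.

\begin{prop}\label{prop:LY}
For all integers $k>N\geq1$ there is $C$ such that, for all $u\in C^\infty(\M;\E)$,
\[
\|\mc Lu\|_{\mc H_N}\leq\theta_N\|u\|_{\mc H_N}+C\|u\|_{H^{-k}}+C\|\X^{N+k}u\|_{H^{-k}},\qquad\theta_N:=5C_g2^{-N}.
\]
\end{prop}

\begin{proof}
We start from
\begin{equation}\label{eq:three}
\|g_*Pu\|_{\mc H_N}\leq\|Ag_*Pu\|_{H^N}+\|g_*P(\Id-A)u\|_{H^{-N}}+\|g_*PAu\|_{H^{-N}},
\end{equation}
and use the facts (A1)--(A3) of Appendix~\ref{sec:appendix}.

For the first term, write $J^NAg_*P=g_*B_1$ with $B_1:=(g^*J^NAg_*)P\in\Psi^N$. By (A1), $\WF(B_1)\subset\Gamma\cap\Phi^{-1}(\WF(A))$. By \eqref{eq:cone1}, the operator $B_1(\Id-A)$ is smoothing, and the principal symbol of $B_1J^{-N}$ has modulus at most $2^{-N}$. Modulo a smoothing operator we have $B_1=(B_1J^{-N})J^NA$, so (A2) gives
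\[
\|Ag_*Pu\|_{H^N}\leq2C_g2^{-N}\|Au\|_{H^N}+C\|u\|_{H^{-k}}.
\]

For the second term, write $J^{-N}g_*P(\Id-A)=g_*B_2J^{-N}$ with
\[
B_2:=(g^*J^{-N}g_*)P(\Id-A)J^N\in\Psi^0.
\]
Its principal symbol is supported in $\Gamma\cap\WF(\Id-A)$. There it has modulus at most $(|\xi|/|\Phi\xi|)^N\leq2^{-N}$, by \eqref{eq:cone2}. Thus (A2) gives
\[
\|g_*P(\Id-A)u\|_{H^{-N}}\leq2C_g2^{-N}\|u\|_{H^{-N}}+C\|u\|_{H^{-k}}.
\]

The third term is at most $C\|Au\|_{H^{-N}}$. By interpolation between $H^N$ and $H^{-k}$, this is at most $C_g2^{-N}\|Au\|_{H^N}+C\|u\|_{H^{-k}}$. Altogether \eqref{eq:three} is bounded by $\theta_N\|u\|_{\mc H_N}+C\|u\|_{H^{-k}}$.

For a diffeomorphism $\mc L=g_*P$, and the proof is complete. For a flow we must add the term $g_*(\Id-P)u$. The principal symbol of $\X$ is $i\xi(X)$, so $\X$ is elliptic outside $\Sigma$, and in particular on $\WF(\Id-P)$. By (A3),
\[
\|g_*(\Id-P)u\|_{\mc H_N}\leq C\|(\Id-P)u\|_{H^N}\leq C\|\X^{N+k}u\|_{H^{-k}}+C\|u\|_{H^{-k}}.\qedhere
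\]
\end{proof}

\subsection{Anosov diffeomorphisms}
\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
Choose $N>\frac12\dim\M$ with $\theta_N<\frac14$, and choose $k>N$. Here $\X=0$, so Proposition~\ref{prop:LY} shows that $\mc L$ extends to a bounded operator on $\mc H_N$. The embedding $\mc H_N\subset H^{-k}$ is compact. Hence there is a closed subspace of finite codimension on which the term $C\|u\|_{H^{-k}}$ is at most $\theta_N\|u\|_{\mc H_N}$. So $\mc L$ is the sum of an operator of finite rank and an operator of norm less than $\frac12$, and its essential spectral radius is less than $\frac12$. The eigenvalues outside the essential spectral radius are the Ruelle resonances.

Let $\Pi$ be the spectral projector of $\mc L$ for the region $\{|z|\geq e^{T\beta_p}\}$. It has finite rank, because $\beta_p\geq0$. The rest of the spectrum lies in a strictly smaller disc. Thus there is $\gamma<\beta_p$ such that
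\begin{equation}\label{eq:decay}
\|\mc L^nu\|_{\mc H_N}\leq Ce^{\gamma Tn}\|u\|_{\mc H_N},\qquad u\in\ker\Pi.
\end{equation}
Let $Z_0:=Z^p\cap\ker\Pi$, which is a closed subspace of finite codimension in $Z^p$. For $u\in Z_0$, the form $\omega=u_\F$ satisfies \eqref{eq:growth} with $C_\omega\leq C\|u\|_{\mc H_N}$, by \eqref{eq:intertwine}, \eqref{eq:decay} and Lemma~\ref{lem:plaques}. Proposition~\ref{prop:criterion} now gives
\[
Z_0\subset B^p\subset Z^p,
\]
together with a continuous linear solution operator on $Z_0$. A subspace containing a closed subspace of finite codimension is itself closed, and this proves (i). For (ii), write $B^p$ as the topological direct sum of $Z_0$ and a finite dimensional space. Choose regular primitives for a basis of the latter, and take the least of the finitely many H\"older exponents involved.

A linear functional on $Z^p$ which vanishes on $B^p$ vanishes on $Z_0$. It therefore has the form $\ell\circ\Pi$, with $\ell$ a functional on $\ran\Pi$. Such a distribution is a finite sum of generalized eigenvectors of the transpose of $\mc L$. Furthermore, $Z^p/B^p$ is a quotient of the $\mc L$-invariant subspace $\Pi Z^p\cong Z^p/Z_0$ of $\ran\Pi$, and by \eqref{eq:intertwine} the operator $\mc L$ acts on this quotient as $f_*^T$. This proves (iii).

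For (iv), let $B_c\supset B^1$ be the space of those $u\in Z^1$ for which $u_\F$ has a continuous primitive. If $B_c\neq B^1$, then $f_*$ has an eigenvector in the finite dimensional space $B_c/B^1$. Its eigenvalue $\lambda$ satisfies $|\lambda|\geq1$ by (iii). Represent it by $u$ with $u_\F=d_\F h$ and $h$ continuous. There is a regular function $\eta$ such that $h\circ f^{-1}-\lambda h-\eta$ is constant on each leaf. The stable leaves of a transitive Anosov diffeomorphism are dense, so after adding a constant to $\eta$ we have
\[
h=\lambda^{-1}(h\circ f^{-1}-\eta).
\]
Let $z$ and $z'$ lie on the same local unstable manifold. Iterating this identity and using the continuity of $h$, we find, for some $\alpha>0$,
\[
|h(z)-h(z')|\leq\sum_{n\geq0}|\eta(f^{-n}z)-\eta(f^{-n}z')|\leq C\operatorname{dist}(z,z')^\alpha.
\]
Along the stable leaves $h$ is uniformly Lipschitz, since $d_\F h=u_\F$. By the local product structure $h$ is H\"older continuous, and so it is regular. This contradicts $u\notin B^1$.
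\end{proof}

\subsection{Contact Anosov flows}
We use the following part of the theorem of Faure and Tsujii on the band structure of the Ruelle spectrum.

\begin{prop}[\cite{FT24}]\label{prop:FT}
Let $\varphi_t$ be a smooth contact Anosov flow and let $\gamma'>\gamma_p$. There is a Hilbert space $\mc W$, with continuous inclusions $C^\infty(M;\E)\subset\mc W\subset H^{-k_0}(M;\E)$ for some $k_0$, on which $(\varphi_{-t}^*)_{t\geq0}$ is a strongly continuous semigroup with the following properties. In the half-plane $\{\Re z\geq\gamma'\}$, the spectrum of the generator $-\X$ consists of finitely many eigenvalues of finite multiplicity, the Pollicott--Ruelle resonances. The resolvent is uniformly bounded in this half-plane outside a compact set.
\end{prop}

Let us match the notation. We apply \cite{FT24} to the vector field $-X$, whose stable bundle is $E_u$, and to the bundle $\Lambda^pT^*M$. The threshold called $\gamma_0^+$ there is the exponential growth rate, in the supremum norm, of the pull-back $\varphi_{-t}^*$ on $|\det E_u|^{-1/2}\otimes\Lambda^pT^*M$. This is the growth rate of
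\[
\sup_{x\in M}\,\|\Lambda^pd\varphi_{-t}(x)\|\,|\det d\varphi_{-t}|_{E_u(x)}|^{1/2}.
\]
Since $p\leq r$, the first factor is comparable to $\|\Lambda^pd\varphi_{-t}|_{E_s(x)}\|$ for $t\geq0$. Since the flow preserves volume, the second is comparable to $|\det d\varphi_{-t}|_{E_s(x)}|^{-1/2}$. So $\gamma_0^+=\gamma_p$.

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Apply Proposition~\ref{prop:FT} with $\gamma'\in(\gamma_p,\beta_p)$. Let $\Pi$ be the spectral projector in $\mc W$ for the resonances with $\Re z\geq\beta_p$; it has finite rank. Choose $\gamma\in(\gamma',\beta_p)$ such that there is no resonance with $\gamma\leq\Re z<\beta_p$. On $\ker\Pi$ the resolvent is bounded in $\{\Re z\geq\gamma\}$. The Gearhart--Pr\"uss theorem \cite{Pru84} therefore gives
\[
\|\varphi_{-t}^*u\|_{\mc W}\leq Ce^{\gamma t}\|u\|_{\mc W},\qquad u\in\ker\Pi,\quad t\geq0.
\]
Choose $N>\frac12\dim M$ with $\theta_N<e^{\gamma T}$, and then $k>\max(N,k_0)$. If $u$ is smooth and $\Pi u=0$, the same is true of $\X^{N+k}u$. Since $\X$ commutes with $\mc L=\varphi_{-T}^*$, Proposition~\ref{prop:LY} gives
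\[
\|\mc L^{n+1}u\|_{\mc H_N}\leq\theta_N\|\mc L^nu\|_{\mc H_N}+Ce^{\gamma Tn}\big(\|u\|_{\mc W}+\|\X^{N+k}u\|_{\mc W}\big).
\]
By induction, $\|\mc L^nu\|_{\mc H_N}\leq Ce^{\gamma Tn}\|u\|_{C^j}$ for some $j$. This estimate replaces \eqref{eq:decay}. As in the proof of Theorem~\ref{thm:diffeo}, Lemma~\ref{lem:plaques} and Proposition~\ref{prop:criterion} show that $Z^p\cap\ker\Pi\subset B^p$, with a continuous linear solution operator. Parts (i) and (ii) follow as before, and every functional on $Z^p$ which vanishes on $B^p$ factors through $\Pi$.
\end{proof}

\section{Leafwise integrals and horospheres}\label{sec:applications}

\subsection{Integrals over chains and leafwise volumes}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) The section $u-\sum_jD_j(u)u_j$ lies in $B^p$ and depends continuously on $u$. So the associated leafwise form has a regular primitive $\eta$ with $\|\eta\|_0\leq C\|u\|_{C^k}$ for some $k$. The first estimate is Stokes' formula for $\eta$. The second one is the first applied to $u=f_*u_j$, because $I_j(f^{-1}c)=\int_c(f_*u_j)_\F$.

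(ii) Assume first that $E_s$ is oriented. The planes close to $E_s(x)$ project isomorphically onto it, so $\mc T$ is oriented near $K$. Its Riemannian volume form, multiplied by a cutoff function, is a section $v\in C^\infty(\G;\Lambda^r\mc T^*)$ with $v_\F=\vol_\F$. The map $Y\mapsto\iota_Y\vol_\F$ is a bijection between regular vector fields and regular $(r-1)$-forms, and $d_\F\iota_Y\vol_\F=(\Div_\F Y)\vol_\F$. So $\mc B$ is the preimage of $B^r$ under the continuous linear map $\phi\mapsto\phi v\in Z^r$, and Theorem~\ref{thm:diffeo} applies.

If $E_s$ is not orientable, $f$ lifts to an Anosov diffeomorphism of the orientation cover of $E_s$. Equation \eqref{eq:div} has a regular solution on $M$ if and only if its lift has one, as one sees by averaging over the deck involution.

(iii) We use Moser's argument \cite{Mos65}. Write $\rho_0-\rho_1=\Div_\F Y$ with $Y$ real and regular, and put $\rho_t:=(1-t)\rho_0+t\rho_1$ and $W_t:=Y/\rho_t$. In foliation charts, $W_t$ is a family of smooth time-dependent vector fields on the plaques which depends continuously on $y$. Its flow $h_t$ therefore consists of homeomorphisms of $M$ that restrict to diffeomorphisms of the leaves. We have $\partial_t\rho_t+\Div_\F(\rho_tW_t)=0$, so $h_t^*(\rho_t\vol_\F)$ does not depend on $t$.
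\end{proof}

\subsection{Geodesic flows}
\begin{proof}[Proof of Theorem~\ref{thm:geodesic}]
Here $r=n-1$. Let $\pi:SV\to V$ be the projection. Its differential identifies $E_s(v)$ with $v^\perp$, and we use the resulting norm on $E_s$.

(i) By the comparison theorem for stable Jacobi fields, the singular values $s_1\geq\dots\geq s_r$ of $d\varphi_{-t}|_{E_s}$ lie in $[e^t,e^{at}]$ for $t\geq0$. Hence $\beta_p\geq p-1$. The quotient in \eqref{eq:gamma} equals $(s_1\cdots s_p)^{1/2}(s_{p+1}\cdots s_r)^{-1/2}$, so
\[
\gamma_p\leq\tfrac12\big(pa-(r-p)\big).
\]
The right hand side is less than $p-1$ exactly when $a<1+(r-2)/p$. For $n\geq4$ this condition is strongest when $p=r$, and it then reads $a<2-\frac2{n-1}$.

To prove the claim about $\mc B$ we may assume, as above, that $V$ is oriented. The volume form of the horospheres is then the restriction to $\F$ of the smooth $r$-form on $SV$ whose value at $v$ is $\pi^*(\iota_v\vol_V)$. We conclude as in the proof of Corollary~\ref{cor:main}(ii), using Theorem~\ref{thm:flow}.

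(ii) Let $\phi\in C^\infty(V)$ be such that $\phi\circ\pi=\Div_\F Y$ with $Y$ regular. Let $\psi$ be an eigenfunction of the Laplacian of $V$, with eigenvalue $s(r-s)$ and $\Re s\geq r/2$. We claim that $\phi$ is orthogonal to $\psi$ whenever $\Re s\geq r-1$.

We lift all functions to the bundle of oriented orthonormal frames of $V$, a compact quotient of $\mathrm{SO}_0(n,1)$, and keep the notation $\varphi_t$ for the frame flow. Let $U_1,\dots,U_r$ be the standard generators of the stable horospherical subgroup. They preserve the Haar probability measure $m$, and satisfy $U_i(h\circ\varphi_t)=e^{-t}(U_ih)\circ\varphi_t$. The field $Y$ lifts to $\sum_iy_iU_i$ with continuous coefficients, and $\phi=\sum_iU_iy_i$. Integration by parts along the $U_i$ gives
\[
\int\phi\,(\bar\psi\circ\varphi_t)\,dm=-e^{-t}\sum_{i=1}^r\int y_i\,\big((U_i\bar\psi)\circ\varphi_t\big)\,dm.
\]
The frame flow is mixing \cite{Moo66} and $U_i\bar\psi$ has mean zero. So the right hand side is $o(e^{-t})$ as $t\to\infty$.

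By the mean value property of eigenfunctions, the left hand side equals $\Xi_s(t)\int\phi\bar\psi\,dm$, where $\Xi_s$ is the spherical function with eigenvalue $s(r-s)$. The classical asymptotics of spherical functions \cite[Chapter IV]{Hel84} give
\[
\limsup_{t\to\infty}e^{(r-\Re s)t}|\Xi_s(t)|>0.
\]
If $\Re s\geq r-1$, this forces $\int\phi\bar\psi\,dm=0$, which proves the claim.

Thus $\mc B$ meets the linear span of the eigenfunctions with $\Re s\geq r-1$ only in $0$. If $r\leq2$, this span contains all eigenfunctions. If $r\geq3$, it is the span of those with eigenvalue at most $r-1=n-2$.
\end{proof}

\appendix
\section{Tools from microlocal analysis}\label{sec:appendix}

We denote by $\Psi^m(\M;\E)$ the classical pseudodifferential operators of order $m$ on a Hermitian bundle over a closed manifold, and by $\WF(B)\subset T^*\M\setminus0$ the wavefront set of such an operator. One has $\WF(BB')\subset\WF(B)\cap\WF(B')$, and an operator with empty wavefront set is smoothing. Given two disjoint closed cones, there is $B\in\Psi^0$, with scalar principal symbol taking values in $[0,1]$, such that $\WF(B)$ misses the first cone and $\WF(\Id-B)$ misses the second. We also use the following standard facts, see \cite[Chapter XVIII]{Hor85} or \cite[Appendix E]{DZ19}.

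\begin{enumerate}[({A}1)]
\item Let $g$ be a diffeomorphism of $\M$ with a smooth lift to $\E$, and let $\Phi$ be its lift to $T^*\M$. If $B\in\Psi^m$ has scalar principal symbol $b$, then $g^*Bg_*\in\Psi^m$ has principal symbol $b\circ\Phi$ and wavefront set $\Phi^{-1}(\WF(B))$.
\item If the principal symbol of $B\in\Psi^0$ has norm at most $c$, where $c>0$, then for every $k$ there is $C$ such that
\[
\|Bu\|_{L^2}\leq2c\|u\|_{L^2}+C\|u\|_{H^{-k}}.
\]
\item If $B\in\Psi^0$ and $B'\in\Psi^m$ is elliptic on $\WF(B)$, then for all $s$ and $k$ there is $C$ such that
\[
\|Bu\|_{H^s}\leq C\|B'u\|_{H^{s-m}}+C\|u\|_{H^{-k}}.
\]
\end{enumerate}

\begin{thebibliography}{GGHW25}

\bibitem[AB22]{AB22} A.~Adam and V.~Baladi, \emph{Horocycle averages on closed manifolds and transfer operators}, Tunis. J. Math. \textbf{4} (2022); arXiv:1809.04062.

\bibitem[Bal22]{Bal22} V.~Baladi, \emph{There are no deviations for the ergodic averages of Giulietti--Liverani horocycle flows on the two-torus}, Ergodic Theory Dynam. Systems \textbf{42} (2022).

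\bibitem[BT07]{BT07} V.~Baladi and M.~Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier \textbf{57} (2007).

\bibitem[BSo13]{BSo13} A.~Bufetov and B.~Solomyak, \emph{Limit theorems for self-similar tilings}, Comm. Math. Phys. \textbf{319} (2013).

\bibitem[BS20]{BS20} O.~Butterley and L.~Simonelli, \emph{Parabolic flows renormalized by partially hyperbolic maps}, Boll. Unione Mat. Ital. \textbf{13} (2020).

\bibitem[DD03]{DD03} A.~Deitmar and C.~Deninger, \emph{A dynamical Lefschetz trace formula for algebraic Anosov diffeomorphisms}, Abh. Math. Sem. Univ. Hamburg \textbf{73} (2003); arXiv:math/0204192.

\bibitem[dR84]{dR84} G.~de Rham, \emph{Differentiable manifolds}, Springer, 1984.

\bibitem[DZ19]{DZ19} S.~Dyatlov and M.~Zworski, \emph{Mathematical theory of scattering resonances}, Amer. Math. Soc., 2019.

\bibitem[Edw17]{Edw17} S.~C. Edwards, \emph{On the rate of equidistribution of expanding translates of horospheres in $\Gamma\backslash G$}, arXiv:1701.04977.

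\bibitem[FGL19]{FGL19} F.~Faure, S.~Gou\"ezel and E.~Lanneau, \emph{Ruelle spectrum of linear pseudo-Anosov maps}, J. \'Ec. polytech. Math. \textbf{6} (2019).

\bibitem[FG18]{FG18} F.~Faure and C.~Guillarmou, \emph{Horocyclic invariance of Ruelle resonant states for contact Anosov flows in dimension 3}, Math. Res. Lett. \textbf{25} (2018).

\bibitem[FRS08]{FRS08} F.~Faure, N.~Roy and J.~Sj\"ostrand, \emph{Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances}, Open Math. J. \textbf{1} (2008).

\bibitem[FT24]{FT24} F.~Faure and M.~Tsujii, \emph{Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum}, Commun. Amer. Math. Soc. \textbf{4} (2024); arXiv:2102.11196.

\bibitem[FF03]{FF03} L.~Flaminio and G.~Forni, \emph{Invariant distributions and time averages for horocycle flows}, Duke Math. J. \textbf{119} (2003).

\bibitem[For22]{For22} G.~Forni, \emph{On the equidistribution of unstable curves for pseudo-Anosov diffeomorphisms of compact surfaces}, Ergodic Theory Dynam. Systems \textbf{42} (2022); arXiv:2007.03144.

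\bibitem[Gal24]{Gal24} D.~Galli, \emph{A cohomological approach to Ruelle--Pollicott resonances and speed of mixing of Anosov diffeomorphisms}, arXiv:2405.17045.

\bibitem[GL19]{GL19} P.~Giulietti and C.~Liverani, \emph{Parabolic dynamics and anisotropic Banach spaces}, J. Eur. Math. Soc. \textbf{21} (2019); arXiv:1412.7181.

\bibitem[GoL08]{GoL08} S.~Gou\"ezel and C.~Liverani, \emph{Compact locally maximal hyperbolic sets for smooth maps: fine statistical properties}, J. Differential Geom. \textbf{79} (2008).

\bibitem[GGHW25]{GGHW25} Y.~Guedes Bonthonneau, C.~Guillarmou, J.~Hilgert and T.~Weich, \emph{Ruelle--Taylor resonances of Anosov actions}, J. Eur. Math. Soc. \textbf{27} (2025).

\bibitem[Hel84]{Hel84} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[HPS77]{HPS77} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

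\bibitem[H\"or85]{Hor85} L.~H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem[Mil76]{Mil76} J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976).

\bibitem[Moo66]{Moo66} C.~C. Moore, \emph{Ergodicity of flows on homogeneous spaces}, Amer. J. Math. \textbf{88} (1966).

\bibitem[Mos65]{Mos65} J.~Moser, \emph{On the volume elements on a manifold}, Trans. Amer. Math. Soc. \textbf{120} (1965).

\bibitem[Pr\"u84]{Pru84} J.~Pr\"uss, \emph{On the spectrum of $C_0$-semigroups}, Trans. Amer. Math. Soc. \textbf{284} (1984).

\bibitem[PSW97]{PSW97} C.~Pugh, M.~Shub and A.~Wilkinson, \emph{H\"older foliations}, Duke Math. J. \textbf{86} (1997).

\bibitem[ST18]{ST18} S.~Schmieding and R.~Trevi\~no, \emph{Self affine Delone sets and deviation phenomena}, Comm. Math. Phys. \textbf{357} (2018); arXiv:1511.07557.

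\bibitem[Tre23]{Tre23} R.~Trevi\~no, \emph{On transversal H\"older regularity for flat Wieler solenoids}, arXiv:2305.03021.

\bibitem[Tsu12]{Tsu12} M.~Tsujii, \emph{Contact Anosov flows and the Fourier--Bros--Iagolnitzer transform}, Ergodic Theory Dynam. Systems \textbf{32} (2012); arXiv:1010.0396.

\end{thebibliography}

\end{document}
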